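\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\X{{\mathbb X}}
\def\bH{{\mathbb H}}
\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\fa{{\mathfrak a}}
\def\fh{{\mathfrak h}}
\def\sK{{\mathsf K}}
\def\ff{{\mathsf f}}
\def\1{{\bf 1}}
\def\tr{{\rm Tr}}
\def\HS{{\rm HS}}
\def\op{{\rm op}}
\def\Ds{D^{\rm s}}
\def\Df{D^{\rm f}}
\def\De{D^{\rm e}}
\def\Pf{\Pi_{\rm f}}
\def\la{\langle}
\def\ra{\rangle}
\def\te{\widetilde\eta}
\def\tZ{\widetilde Z}
\def\tD{\widetilde D}
\newcommand{\kn}[1]{|\!|\!|#1|\!|\!|}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt

\title[Colliding condensates and the GP hierarchy]
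{On the dynamics of colliding Bose-Einstein condensates and the breakdown of the Gross-Pitaevskii hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the effective equations for two colliding Bose-Einstein condensates from the $N$-body Schr\"odinger equation on $\R^2\times\T$, in the Gross-Pitaevskii (GP) scaling and without smallness assumptions. For momenta of order $N$ the equations are dissipative, and the coupling constant is given by the complex forward scattering amplitude. Moreover, we show that a positive fraction of the particles leaves the condensate and forms a halo, distributed according to the differential cross section. In particular, the GP hierarchy fails to describe the repulsive Bose gas at these energies.
\end{abstract}

\maketitle

\section{Introduction}

A gas of $N$ bosons with a repulsive interaction of range $1/N$ is described, as $N\to\infty$, by the cubic Gross-Pitaevskii (GP) hierarchy, provided that the energy per particle stays bounded. The particles are then so slow that only the scattering length matters, and a complete condensate remains complete. In this paper, we determine the limit when two condensates run through each other with momenta of order $N$, so that their wavelength is comparable to the range of the interaction. The number of collisions is then of order $N$. We prove that the unitary $N$-body dynamics converges to an {\em irreversible} system of nonlinear Schr\"odinger equations, and we identify the momentum distribution of the particles that this system loses.

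Our approach does not compare energies. We remove the primary collisions by a Gaussian transformation, solve approximately for the collisions that remain, and control the error by a smoothing estimate for few-body Schr\"odinger operators on a waveguide.

A second goal is to understand the role of the energy condition. Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS} proved scattering for the defocusing GP hierarchy under an energy growth condition, and showed that the focusing hierarchy is ill-posed without it. We show that a restriction on the energy is also needed in the defocusing case, for a different reason: without it, the hierarchy is no longer the limit of the particle system. For colliding condensates we locate the threshold exactly, at an energy per particle of order $N^2$.

The derivation of mean field equations for bosons goes back to Hepp \cite{He} and Spohn \cite{Sp}. The GP equation was derived by Erd\H{o}s, Schlein and Yau \cite{ESY1,ESY2}; see \cite{CHPS2} for a proof of their uniqueness theorem via quantum de Finetti. Rates of convergence were obtained in \cite{Pi,BOS,BS}, and a norm approximation in \cite{COS}. In all these works, the condensate has bounded kinetic energy and the depleted fraction tends to zero. Collision terms near a condensate were derived by Chen and Hott \cite{CH}, at the level of the fluctuations and in a mean field regime.

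Collisional loss and scattering halos have been observed since the first experiments with fast condensates \cite{Chi,Bu}. Band, Trippenbach, Burke and Julienne \cite{BTBJ} proposed to describe the loss by envelope equations with a complex coupling constant. K\"ohler and Burnett \cite{KB} obtained such equations, with the full scattering amplitude, by a formal truncation of the cumulant hierarchy; see also \cite{MT}. The system derived below is the form that these equations take in a ring. To our knowledge, no equation of this type has previously been derived rigorously from elastic many-body dynamics.

\subsection{Definition of the model}\label{ssec-model}

Let $\X=\R^2\times\T$ with $\T=\R/2\pi\Z$. We write $x=(y,z)$ for positions, $p=(p_\perp,p_z)\in\R^2\times\Z$ for momenta, and $e$ for the unit vector in the $z$-direction. On the symmetric subspace of $L^2(\X^N)$, we consider
\begin{equation}\label{eq-HN}
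H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx).
\end{equation}
We assume that $V\in C_c^\infty(\R^3)$ is radial, nonincreasing in $|x|$ and not identically zero. Its size is arbitrary. To simplify the notation, we take its support in the unit ball. The $k$-particle marginals of a state $\Psi_N$, normalized to trace one, are denoted by $\gamma_N^{(k)}$.

\subsection{The scattering amplitude}

For $\kappa\geq0$, let $\psi_\kappa$ solve $(-2\Delta+V)\psi_\kappa=2\kappa^2\psi_\kappa$ on $\R^3$ with
\[
\psi_\kappa(x)=e^{i\kappa z}+f(x/|x|)\frac{e^{i\kappa|x|}}{|x|}+O(|x|^{-2}),\qquad
f({\bf n})=-\frac1{8\pi}\int e^{-i\kappa{\bf n}\cdot x}V\psi_\kappa\,dx ,
\]
see \cite{ReS}. For $\kappa=0$ one has $f=-\fa$, where $\fa$ is the scattering length. The amplitude for identical bosons is $\ff({\bf n})=f({\bf n})+f(-{\bf n})$, and we define
\begin{equation}\label{eq-g}
g(\kappa):=-8\pi\,\ff(e).
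\end{equation}
This function is locally Lipschitz, and $g(0)=16\pi\fa$. The optical theorem states that
\begin{equation}\label{eq-optical}
{\rm Im}\,g(\kappa)=-\kappa\int_{S^2}|\ff({\bf n})|^2d{\bf n}.
\end{equation}
This is strictly negative for $\kappa>0$. Indeed, for large even angular momentum the regular radial solutions with and without $V$ are both positive on $(0,1]$. Their Wronskian at $1$ is then nonzero, so this partial wave is scattered.

\subsection{The effective equations}

Let $\la\,\cdot\,\ra_z$ denote the average over $z\in\T$. The envelopes $A_\pm$ of the two condensates will solve
\begin{equation}\label{eq-eff}
i\partial_tA_\pm=-\Delta A_\pm+8\pi\fa\,|A_\pm|^2A_\pm+g(\kappa)\,\la|A_\mp|^2\ra_z\,A_\pm .
\end{equation}
The average appears because the condensates circle the ring many times per unit time. The system is locally well-posed in $H^2(\X)$, and preserves the Schwartz class $\mathcal S(\X)$. By \eqref{eq-optical}, a solution of initial mass one satisfies
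\begin{equation}\label{eq-mass}
\sum_\pm\|A_\pm(t)\|^2=1-4\kappa\,\cI(t)\int_{S^2}|\ff|^2,\qquad
\cI(t):=\int_0^t\!\!\int_\X|A_+|^2\la|A_-|^2\ra_z\,dx\,ds .
\end{equation}

\section{Statement of main results}

\subsection{Derivation of the effective equations}

Let $K=K_N$ be integers with
\begin{equation}\label{eq-K}
K\geq N^{3/4},\qquad K/N\to\kappa\in[0,\infty).
\end{equation}
Given envelopes $A_\pm$, we set
\begin{equation}\label{eq-phi}
\phi=\phi_++\phi_-,\qquad \phi_\pm(t,y,z)=e^{\pm iKz-iK^2t}A_\pm(t,y,z\mp2Kt).
\end{equation}

\begin{theorem}\label{thm-1}
Assume \eqref{eq-K}, and let $V$ be as in Section \ref{ssec-model}. Let $A_\pm\in C^\infty([0,T];\mathcal S(\X))$ solve \eqref{eq-eff}, with $\|A_+(0)\|^2+\|A_-(0)\|^2=1$. Let $\gamma_N^{(k)}(t)$ be the marginals of
\[
\Psi_N(t)=e^{-itH_N}\big(\phi(0)/\|\phi(0)\|\big)^{\otimes N}.
\]
Then, for every $k$ and all large $N$,
\[
\sup_{t\in[0,T]}\Big\|\gamma_N^{(k)}(t)-\big(|\phi(t)\ra\la\phi(t)|\big)^{\otimes k}\Big\|_\HS
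\leq C\big(N^{-c}+|K/N-\kappa|\big),
\]
where $c>0$ is an absolute constant and $C$ is independent of $N$.
\end{theorem}

\subsection{The halo and the energy threshold}

The Hilbert-Schmidt norm in Theorem \ref{thm-1} cannot in general be replaced by the trace norm, because of \eqref{eq-mass}. Our second result accounts for the missing mass.

\begin{theorem}\label{thm-2}
Under the assumptions of Theorem \ref{thm-1}, the largest eigenvalue of $\gamma_N^{(1)}(t)$ converges to the mass \eqref{eq-mass}, and the second largest tends to zero. For every bounded continuous $F$ on $\R^3$,
\begin{equation}\label{eq-halo}
\lim_{N\to\infty}\tr\big(F(p/N)\gamma_N^{(1)}(t)\big)
=\sum_\pm\|A_\pm(t)\|^2F(\pm\kappa e)+4\kappa\,\cI(t)\int_{S^2}F(\kappa{\bf n})|\ff({\bf n})|^2d{\bf n}.
\end{equation}
In particular, if $\la|A_+(0)|^2\ra_z\la|A_-(0)|^2\ra_z\not\equiv0$, the following dichotomy holds.
\begin{itemize}
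\item If $K=o(N)$, the gas remains completely condensed on $[0,T]$, and the convergence in Theorem \ref{thm-1} also holds in trace norm.
\item If $K/N\to\kappa>0$, the limiting condensate fraction is strictly less than one at every time $t>0$.
\end{itemize}
\end{theorem}

\subsection{Remarks}
\begin{itemize}
\item In the second case, the dynamics is not described by the GP equation for any real value of the coupling, since that equation conserves mass. The limiting hierarchy $(|A\ra\la A|)^{\otimes k}$, with $A=(A_+,A_-)$, is admissible in the sense of \cite{CHPS} only at $t=0$. Its de Finetti measure leaves the unit sphere at once. Thus the dynamics itself produces the situation of the weak quantum de Finetti theorem \cite{LNR}.
\item For $\kappa>0$ and envelopes independent of $z$, every $T<\infty$ is allowed. Indeed, \eqref{eq-mass} bounds $A_+A_-$ in $L^2_{t,y}$. On each of finitely many intervals where this norm is small, the last term of \eqref{eq-eff} is a small perturbation in $L^{4/3}_{t,y}$ of the defocusing cubic equation on $\R^2$. Dodson's $L^4_{t,y}$ bound for the latter \cite{Do} and the stability theory in \cite{TVZ} then give a global solution.
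\item The periodic direction keeps the condensates in contact, while the two free directions let the scattered particles escape. We do not treat a single passage of two long clouds in $\R^3$, which is the geometry of \cite{BTBJ}.
\end{itemize}

\section{Proof of Theorem \ref{thm-1}}

Three kinds of collisions have to be followed. Those between two condensate particles number about $N$; they are removed in Section \ref{ssec-gauss}. A condensate particle may also hit a slow excitation, producing a fast pair, or a member of a scattered pair, producing a fast triple. These two processes are solved in Section \ref{ssec-cluster}. Sections \ref{ssec-app} and \ref{ssec-stab} show that all other processes can be neglected.

\subsection{Conventions}

By Gronwall's inequality, the solution of \eqref{eq-eff} with $g(K/N)$ in place of $g(\kappa)$ and the same data exists on $[0,T]$ for large $N$. It obeys uniform Schwartz bounds and is within $O(|K/N-\kappa|)$ of $A_\pm$. Hence we may assume in this section that $\kappa=K/N$.

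All estimates are uniform in $t\in[0,T]$, and $L^p_t$ refers to this interval. A quantity is {\em small} if it is $O(N^{-c})$ for an absolute constant $c>0$, and {\em negligible} if it is $O(N^{-l})$ for every $l$. We write $a\prec b$ if $a\leq C_\epsilon N^\epsilon b$ for every $\epsilon>0$.

For any number $n$ of particles, $H_0$ is the kinetic energy, $P$ is the total momentum, and $H^{(n)}=H_0+\sum_{i<j}V_N(x_i-x_j)$. For two variables $x,x'$ we use the midpoint $X=(Y,Z)$, the difference $r=x-x'$, and the relative momentum $\xi=(p-p')/2=(\xi_\perp,j)$, with $j\in P_z/2+\Z$. Then $H_0=P^2/2+2\xi^2$. Kernels are identified with operators. We put
\[
v(r)=N\,\1(|r|\leq1/N),\qquad v_{ij}=v(x_i-x_j),
\]
so that $V_N\lesssim v^2$ and $\|v\|_2^2\lesssim1/N$.

\subsection{Smoothing estimates}

For a unitary group $U(t)$ and bounded operators $S(t)$, let $\kn S$ be the best constant in Kato's inequality \cite{Ka}
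\[
\|S(t)U(t)\psi\|_{L^2_t}\leq\kn S\,\|\psi\|.
\]
Unless stated otherwise, $U(t)=e^{-itH_0}$. All estimates of this subsection hold for functions with values in an auxiliary Hilbert space.

\begin{lemma}\label{lm-duh}
Let $\|S_1\|,\|S_2\|\leq N^2$ and $\psi(t)=\int_0^tU(t-s)S_2(s)^*f(s)ds$. Then
\[
\|\psi\|_{L^\infty_t}\leq\kn{S_2}\|f\|_{L^2_t},\qquad
\|S_1\psi\|_{L^2_t}\lesssim\big(\kn{S_1}\kn{S_2}\log N+N^{-10}\big)\|f\|_{L^2_t}.
\]
The same holds with $\int_t^T$ in place of $\int_0^t$.
\end{lemma}

\begin{proof}
The first bound is dual to the definition. For the second, decompose $\{s<t\}$ into dyadic squares, as in \cite{CK}. The squares of one generation have disjoint sides, and together contribute at most $\kn{S_1}\kn{S_2}$. After $C\log N$ generations, only a strip of width $N^{-14}$ is left.
\end{proof}

\begin{lemma}\label{lm-free}
For the free evolution, the following hold.
\begin{itemize}
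\item[(a)] $\kn{v_{12}}\lesssim1$. If $N^{-1}\leq\theta\leq1$ and $\mathbb D$ is a disc of radius $\theta N$, whose center may depend on $p_1+p_2,p_3,p_4,\dots$, then $\kn{v_{12}\1(p_{1\perp}\in\mathbb D)}\lesssim\theta^{1/4}$.
\item[(b)] $\kn{F(y_1-y_2)}\lesssim\|F\|_{L^2(\R^2)}$.
\item[(c)] $\kn{\la y_1\ra^{-1}\1(|p_{1\perp}|\geq R)}\lesssim R^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (c) is the local smoothing estimate on $\R^2$ \cite{CS}. For the others, Plancherel's theorem in $t$ gives $\kn S\lesssim\sup_E\|S\1_{[E,E+1]}(H_0)\|$. We fix $p_1+p_2$ and the other momenta. For each $j$, the energy window confines $\xi_\perp$ to an annulus of area at most $\pi/2$. This proves (b).

For (a), let $\|\psi\|=1$ and $b_j=\sup_{\xi_\perp}|\widehat{v\psi}(\xi_\perp,j)|^2$. Cauchy-Schwarz gives $b_j\lesssim1/N$. Cauchy-Schwarz in $r_\perp$ and Parseval in $r_z$ give $\sum_jb_j\lesssim1$, which is the first claim. At a fixed energy, $\xi_\perp$ lies on one circle for each $j$. At most $O(\sqrt\theta N)$ of these circles have radius below $\sqrt\theta N$, and $\mathbb D$ covers a fraction $O(\sqrt\theta)$ of each of the others. This gives the second claim.
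\end{proof}

We call a time dependent wave function a {\em small forcing} if it has the form $f_0+\sum_\alpha S_\alpha^*f_\alpha$, where $\|S_\alpha\|\leq N$ and
\[
\|f_0\|_{L^1_t}+\sum_\alpha\big(\kn{S_\alpha}+N^{-1}\big)\|f_\alpha\|_{L^2_t}\quad\mbox{is small}.
\]
This class is preserved by projections commuting with $H_0$. By Lemmas \ref{lm-duh} and \ref{lm-free}, if $\psi(0)=0$ and $(i\partial_t-H_0)\psi$ is a small forcing, then
\begin{equation}\label{eq-smallforcing}
\|\psi\|_{L^\infty_t}\ \mbox{ and }\ \|v_{ij}\psi\|_{L^2_t}\ \mbox{ are small}.
\end{equation}

For two particles we need an estimate without logarithmic loss. Let $R_\X(E)$ and $R(E)$ denote $(-2\Delta_r-E-i)^{-1}$ on $\X$ (with periodic or antiperiodic conditions) and on $\R^3$, and let
\[
\sK f(t)=-i\sqrt{V_N}\int_0^te^{-i(t-s)H_0}\sqrt{V_N}f(s)\,ds .
\]

\begin{lemma}\label{lm-two}
Uniformly in $E\in\R$, $\|v(R_\X(E)-R(E))v\|\lesssim N^{-1}\log N$. For large $N$, the operator $(1-\sK)^{-1}$ is uniformly bounded on $L^2([0,t];L^2(\X^2))$, $t\leq T$.
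\end{lemma}

\begin{proof}
For $|E|\leq N^{10}$, the method of images bounds the kernel of the difference on $|r|,|r'|\leq1/N$ by $C\sum_{n\geq1}n^{-1}e^{-cn/N^5}\lesssim\log N$. Now use $\|v\|_2^2\lesssim1/N$.

For $|E|>N^{10}$, each term is small separately. We use the bound $C\rho|\lambda|^{-1/2}$ for the free resolvent at energy $\lambda$, localized on both sides to a ball of radius $\rho$ \cite{AH}. It applies to $R(E)$ and, in two dimensions, to all modes $j$ with $|E-2j^2|\geq N^4$. At most two modes remain. Their kernels are $O(|\log|r_\perp-r'_\perp||)$, and they contribute $O(N^{-1}\log N)$ in Hilbert-Schmidt norm.

To solve $(1-\sK)f=f_0$ on $[0,t]$, extend $f_0$ by zero, solve on $[0,\infty)$, and take the Fourier transform of $e^{-t}f$. At fixed $P$, the operator $1-\sK$ becomes $1+\sqrt{V_N}R_\X(E)\sqrt{V_N}$. Up to a small error and a dilation, this is $1+\sqrt V(-2\Delta-\lambda)^{-1}\sqrt V$ on $\R^3$, with ${\rm Im}\,\lambda>0$. The latter has a uniformly bounded inverse, because $V\geq0$ has no eigenvalues and no zero energy resonance \cite{ReS}.
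\end{proof}

The last estimate is the only place where the monotonicity of $V$ is used. We prove it in Section \ref{sec-few}.

\begin{lemma}\label{lm-few}
For $U(t)=e^{-itH^{(n)}}$, $n\geq2$ and $E\geq1$, there is an absolute constant $C$ such that
\[
\kn{v_{ij}\1(H^{(n)}\leq EN^2)}\lesssim(nE\log N)^C .
\]
\end{lemma}

\subsection{The primary collisions}\label{ssec-gauss}

We measure momenta with the weight
\[
\omega(p)=\min_{n\in\Z}\big(1+|n|+|p-nKe|\big).
\]
It is even and subadditive, $|p_\perp|\leq\omega$ and $|p|\lesssim N\omega$. The set $\{\omega\leq\lambda\}$ has measure $O(\lambda^4)$, and $\int\omega^l|\widehat\phi_\pm|\leq C_l$. Cauchy-Schwarz in the total momentum gives
\begin{equation}\label{eq-sob}
\sup_x\|F(x,\cdot)\|\lesssim\|\omega(P)^3F\| .
\end{equation}
Likewise, suppose that a group of variables contains $x$ but not $x'$, and that its total momentum is confined to $\{\omega\leq\lambda\}$. Then
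\begin{equation}\label{eq-bern}
\|v(x-x')F\|\lesssim N^{-1/2}\lambda^2\|F\| .
\end{equation}
We call $F$ {\em regular} if $\|\omega(P)^lF\|+\|(H_0/N^2)^lF\|\leq C_lN^C$ for all $l$, with $C$ independent of $l$. For every $\epsilon>0$, the part of such a function with $\omega(P)>N^\epsilon$ or $H_0>N^{2+\epsilon}$ is negligible. We define the slow and fast one-particle projections
\[
\Pi=\1(\omega(p)\leq\Lambda),\qquad\Pf=\1(|p_\perp|\geq N^{1/4}),\qquad\Lambda=N^{1/50}.
\]

Let $\psi_{++}=\psi_{--}=\psi_0$, $\psi_{+-}=\psi_\kappa$ and $\psi_{-+}=\psi_\kappa(-\,\cdot)$. Near the diagonal, we put
\[
u(t,x,x')=N\sum_{\sigma,\sigma'=\pm}\phi_\sigma(t,X)\phi_{\sigma'}(t,X)\,\psi_{\sigma\sigma'}(Nr),\qquad m=V_Nu .
\]
The symmetric kernel $m$ is regular. As an operator, it is an integrable superposition of translations composed with multiplications by $\phi_\sigma\phi_{\sigma'}$. Hence $\la y\ra m\la y\ra$ is uniformly bounded, and so is the action of $m$ on one variable of a function in the norm $\|\omega(P)^l\cdot\|$. The wave function of the scattered pairs is
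\[
q(t)=-i\int_0^te^{-i(t-s)H_0}m(s)\,ds ,
\]
which is also regular.

\begin{lemma}\label{lm-q}
The pair function has the following properties.
\begin{itemize}
\item[(a)] $\|q\|_\HS^2\lesssim N$ and $\|q(x,\cdot)\|^2\prec\la y\ra^{-1}$.
\item[(b)] $\|q(1-\Pi-\Pf)\|_\HS$ and $\|q\Pf\|_\op$ are small.
\item[(c)] $\|v(N\phi\otimes\phi+q-u)\|_{L^2_t}$ is small.
\end{itemize}
\end{lemma}

\begin{proof}
Expand the envelopes in Fourier series in $z$. Then $\phi_\sigma\phi_{\sigma'}$ is a sum over $n,n'\in\Z$ of terms $e^{i(n+n')Z-i(n^2+n'^2)t}\alpha(t,Y)$. The coefficients $\alpha$ are smooth in $t$ and Schwartz in $Y$, and they decay rapidly in $|n-\sigma K|+|n'-\sigma'K|$. It suffices to treat one term for which this distance is at most $\Lambda/4$. Let $j_0=(n-n')/2$. Up to the same phase factor, its contribution to $q$ is
\[
\sum_{j\in j_0+\Z}\int e^{i\xi\cdot r}\,\widehat{V\psi_{\sigma\sigma'}}(\xi/N)\,\beta(t,2\xi^2-2j_0^2,Y)\,d\xi_\perp ,
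\]
where $\beta(t,\lambda)$ is a constant times $\int_0^te^{-i(t-s)(\lambda-\Delta_Y/2)}\alpha(s)ds$. After integration by parts, all Schwartz seminorms of $\beta(t,\lambda)$ are $O(\la\lambda\ra^{-1})$.

(a) Each $j$ contributes $O(\la j/N\ra^{-2})$ to $\|q\|^2_\HS$, which gives the first bound. The amplitude is radial in $\xi_\perp$, so the angular integral is a Bessel function, of size $O((|\xi_\perp||r_\perp|)^{-1/2})$. The $j$-th integral is therefore
\[
\prec\la Y\ra^{-3}|r_\perp|^{-1/2}\la j^2-j_0^2\ra^{-1/4}\la j/N\ra^{-1}.
\]
Squaring, summing over $j$ and integrating over $y'$ gives the second bound.

(b) On the range of $1-\Pi-\Pf$ in the second variable, we have $|\xi_\perp|\leq2N^{1/4}$ and $|\xi\pm j_0e|\geq\Lambda/2$, up to a negligible part. We integrate $\la\xi^2-j_0^2\ra^{-2}$ over this region. If $\sigma=\sigma'$, then $|j_0|\leq\Lambda/8$ and the result is $O(\Lambda^{-1})$. If $\sigma\neq\sigma'$, the modes $j=\pm j_0$ give $O(\Lambda^{-2})$. For the other modes, $|\xi^2-j_0^2|\gtrsim K\min_\pm|j\mp j_0|$ by \eqref{eq-K}, and they give $O(N^{1/2}K^{-2})$. Next, as an operator, $q=-i\int_0^te^{i(t-s)\Delta}m(s)e^{i(t-s)\Delta}ds$. So $\|q\Pf\|_\op\lesssim N^{-1/8}$ by Lemma \ref{lm-free}(c).

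(c) Extend $\alpha$ to $t\geq0$ with compact support. Take the Fourier transform in $Y$, and the Laplace transform at the frequency $n^2+n'^2+\tau+i$. Then
\[
\widehat q=-R_\X(E)V_N\widehat u,\qquad E=2j_0^2+\tau-P_\perp^2/2,\qquad|\widehat\alpha|\lesssim\la\tau\ra^{-1}\la P_\perp\ra^{-5}.
\]
We replace $R_\X(E)$ by the outgoing resolvent on $\R^3$ at the energy $(\sigma-\sigma')^2K^2/2$. By Lemma \ref{lm-two} and the explicit kernel on $\R^3$, this changes $vR_\X(E)v$ by at most
\[
C\min\big(1,\,N^{-1}(\la\tau\ra^{1/2}+|P_\perp|+\Lambda)\big).
\]
Since $\|vu\|\lesssim\sqrt N$, the resulting error in $L^2_t$ is $\prec\Lambda N^{-1/2}$. After the replacement, the Lippmann-Schwinger equation says that $q$ equals $u$ minus its incoming plane waves. The sum of these is $N\phi\otimes\phi+O(1)$ on $|r|\leq1/N$, where the error decays rapidly in $y$.
\end{proof}

We pass to the bosonic Fock space $\cF$ over $L^2(\X)$. Let $\Omega$ be its vacuum, $\cN$ the number operator, $\cK$ the kinetic energy, and $\bH=\bigoplus_nH^{(n)}$. We write $\cA_{xx'}=a_xa_{x'}$. For an $\cF$-valued function $F_{xx'}$ and a family of operators $D_{xx'}$, we set
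\[
\|F\|_V^2=\int V_N(x-x')\|F_{xx'}\|^2dxdx',\qquad D^\dagger F=\frac12\int V_N(x-x')D_{xx'}^*F_{xx'}\,dxdx' .
\]
The norm of $\|F\|_V$ in $L^2_t$ is written $\|F\|_{L^2_tV}$. Completing the square, we have
\begin{equation}\label{eq-square}
\bH=\bH_0+(\cA-u)^\dagger(\cA-u),\qquad\bH_0=\cK+\cA^\dagger u+u^\dagger\cA-u^\dagger u .
\end{equation}
Squares of this kind are used for the ground state energy in \cite{FS}, and pair excitations are used for the dynamics in \cite{GMM,BOS}. Here, however, the quadratic Hamiltonian $\bH_0$ creates about $N$ pairs.

Let $U_0(t)$ be the propagator of $\bH_0$, let $W$ be the Weyl operator of $\sqrt N\phi(0)$, and set $G(t)=U_0(t)We^{it\cK}$. The Heisenberg equation for $\bH_0$ is $i\partial_ta=-\Delta a+ma^*$. Hence
\begin{equation}\label{eq-G}
G^*a_xG=\sqrt N\phi(x)+a_x+c_x,\qquad c=h+\mu a+\nu a^*,\qquad\nu=q+\nu',
\end{equation}
where the function $h$ and the kernels $\mu,\nu'$ vanish at $t=0$ and solve
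\begin{align}
i\partial_t\mu&=[-\Delta,\mu]+m\overline q+m\overline{\nu'},\qquad
i\partial_t\nu'=-\Delta\nu'-\nu'\Delta+m\overline\mu,\label{eq-munu}\\
i\partial_th&=-\Delta h+m\overline h+\sqrt N\big(m\overline\phi-(i\partial_t+\Delta)\phi\big).\label{eq-h}
\end{align}

\begin{lemma}\label{lm-G}
The functions $h,\mu,\nu'$ are regular, $\|\mu\|_\op+\|\nu\|_\op\lesssim1$, and $\|\mu\|_\HS+\|\nu'\|_\HS\prec1$. Moreover, the quantities
\[
\|h\|,\qquad\|\mu(1-\Pi)\|_\HS,\qquad\|\nu'(1-\Pi)\|_\HS,\qquad\|v\nu'\|_{L^2_t}
\]
are small.
\end{lemma}

\begin{proof}
The first claims follow from Gronwall's inequality, since $\|m\|_\op+\|q\|_\op\lesssim1$, and $\|m\overline q\|_\HS\prec1$ by Lemma \ref{lm-q}(a). For regularity we use the weights $\omega(P)^l$ and $\la p'/N\ra^l$, where $p'$ is the momentum of the second variable.

Multiply \eqref{eq-munu} by $1-\Pi$ from the right. By Lemma \ref{lm-q}(b), the source becomes $m\overline q\Pf$, up to a small error. This kernel is regular, so up to a negligible part its first variable has $|p_\perp|\geq N^{1/4}/2$. Since $\|\la y\ra m\overline q\|_\HS\prec1$, its Duhamel integral is small by Lemma \ref{lm-free}(c). By Gronwall's inequality, $\mu(1-\Pi)$ and $\nu'(1-\Pi)$ are small. Then $v\nu'(1-\Pi)$ is small in $L^2_t$ by \eqref{eq-smallforcing}, and $v\nu'\Pi$ is small by \eqref{eq-bern}.

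The effective equations enter in the estimate of $h$. The envelopes vary by $O(1/N)$ across the support of $V_N$. Therefore, up to $O(1/N)$ in $L^2$,
\[
m\overline\phi=\sum_{\sigma,\sigma',\sigma''}\phi_\sigma\phi_{\sigma'}\overline{\phi_{\sigma''}}
\int V\psi_{\sigma\sigma'}\,e^{-i\kappa(\frac{\sigma+\sigma'}2-\sigma'')z}dx .
\]
The coefficient of $|\phi_\pm|^2\phi_\pm$ is $8\pi\fa$, and that of $|\phi_\mp|^2\phi_\pm$ is $g(\kappa)$. By \eqref{eq-eff}, subtracting $(i\partial_t+\Delta)\phi$ leaves only the terms $\phi_\pm^2\overline{\phi_\mp}$ and $(|\phi_\mp|^2-\la|\phi_\mp|^2\ra_z)\phi_\pm$. Expand these into products of Fourier modes $n_1,n_2,n_3$, the last one conjugated. Relative to the free evolution, such a product oscillates with frequency $2(n_1-n_3)(n_2-n_3)$. This has modulus $\gtrsim K$, except for negligible terms. Integration by parts in time and Gronwall's inequality give $\|h\|\lesssim\sqrt N/K\leq N^{-1/4}$.
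\end{proof}

By \eqref{eq-square}, we have $(i\partial_t-\bH)G=G(i\partial_t-L)$, where
\begin{equation}\label{eq-L}
L(t)=\cK+Z^\dagger Z,\qquad Z=G^*\cA G-u=:\cA+D .
\end{equation}
We split $D=\Ds+\Df+\De$ into a slow part, a fast part and an error:
\begin{align*}
\Ds_{xx'}&=\sqrt N\big(\phi(x)b_{x'}+\phi(x')b_x\big),\qquad b=a+\mu\Pi a+\nu\Pi a^*,\\
\Df_{xx'}&=\sqrt N\big(\phi(x)(q\Pf a^*)_{x'}+\phi(x')(q\Pf a^*)_x\big)=:\int\chi(x,x',x'')a^*_{x''}dx'',\\
\De_{xx'}&=\sqrt N\big(\phi(x)c'_{x'}+\phi(x')c'_x\big)+c_xa_{x'}+c_{x'}a_x+c_xc_{x'}\\
&\qquad+\nu'(x',x)+(N\phi\otimes\phi+q-u)(x,x').
\end{align*}
Here $c'=h+\mu(1-\Pi)a+\big(\nu'(1-\Pi)+q(1-\Pi-\Pf)\big)a^*$.

Let $\rho(x)=|h(x)|^2+\|\mu(x,\cdot)\|^2+\|\nu(x,\cdot)\|^2$. By \eqref{eq-sob} and Lemmas \ref{lm-q}(a) and \ref{lm-G}, we have $\|\rho\|_\infty+\|\rho\|_2\prec1$. Since $\int V_N\lesssim1/N$, the terms $c_xa_{x'}$ and $c_xc_{x'}$ have size $N^{-1/2}\|\rho\|_\infty^{1/2}$ and $N^{-1/2}\|\rho\|_2$. The other terms of $\De$ were estimated in the two lemmas. Thus, for $\Xi$ with at most $n$ particles,
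\begin{equation}\label{eq-D}
\|\Ds\Xi\|_V+\|\Df\Xi\|_V\prec(n+1)\|\Xi\|,\qquad\|\De\Xi\|_V\leq(n+1)\,d(t)\|\Xi\|,
\end{equation}
where $\|d\|_{L^2_t}$ is small. The dual bounds hold for the operators $D^\dagger$.

\subsection{Pairs and triples}\label{ssec-cluster}

We now treat fast pairs and triples as independent bosons, a familiar device for composite particles. Define subspaces $\fh_n$ of the symmetric functions in $L^2(\X^n)$, $n=1,2,3$, as follows. In all three, $\omega(P)\leq\Lambda^2$. In addition:
\begin{itemize}
\item Functions in $\fh_2$ have $|\xi_\perp|\geq N^{1/4}$, and are invariant under rotations of $r_\perp$.
\item Functions in $\fh_3$ have $|p_{i\perp}|\geq N^{1/4}$ for all $i$, and $|\cJ|\leq\Lambda$, where $\cJ$ is the total angular momentum about the $z$-axis.
\end{itemize}
The projections $Q_n$ onto $\fh_n$ commute with $H_0$. We refer to the quanta of $\fh_1\oplus\fh_2\oplus\fh_3$ as {\em clusters}. Every member of a pair or triple has $|p_\perp|\geq N^{1/4}/2$. Along the orbits of the relevant rotations, their wave functions are trigonometric polynomials of degree at most $\Lambda$. Hence, for every disc $\mathbb D$ of radius $\Lambda^2$,
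\begin{equation}\label{eq-diffuse}
\|\1(p_{1\perp}\in\mathbb D)Q_n\|\leq\beta_N:=C(\Lambda^3N^{-1/4})^{1/2},\qquad n=2,3 .
\end{equation}
The number $\beta_N$ is small.

We fix $M=N^\delta$, where $\delta>0$ is a sufficiently small absolute constant. None of the exponents in the small quantities above depends on $\delta$. We can therefore absorb into them the factors $M^C$, with absolute $C$, that occur below.

Vectors with finitely many particles are polynomials in the creation operators applied to $\Omega$, so they can be multiplied. Let $\Phi$ be the multiplicative linear map from the Fock space over $\fh_1\oplus\fh_2\oplus\fh_3$ to $\cF$ which is the identity on each $\fh_n$. It intertwines the kinetic energies.

\begin{lemma}\label{lm-Phi}
On vectors with at most $2M$ clusters, $\|\Phi\|\leq M^C$.
\end{lemma}

\begin{proof}
It suffices to consider a unit vector $\Xi$ with a fixed number of clusters of each size. We view it as a function of all particle variables, which are grouped by a partition $\pi$. Then $\|\Phi\Xi\|^2=\sum_{\pi'}\la\Xi,\Xi_{\pi'}\ra$. Here $\pi'$ runs over the partitions of the same type, and $\Xi_{\pi'}$ is $\Xi$ with its variables regrouped. By the momentum supports, only those $\pi'$ with the same singletons as $\pi$ contribute.

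Suppose that $l$ blocks of $\pi$ are not blocks of $\pi'$. Each of them is split by $\pi'$, unless it is a pair contained in a new triple. There are as many new triples as lost ones, and every lost triple is split. So at least $l/2$ blocks are split.

For each split block $\mathcal C$, choose a block $\mathcal C'$ of $\pi'$ which meets it in exactly one particle. The block $\mathcal C'$ meets at most two other blocks of $\pi$. We can thus select $l/10$ split blocks such that no $\mathcal C'$ belonging to one of them meets another. On the support of $\Xi_{\pi'}$, the total transverse momentum of $\mathcal C'$ is at most $\Lambda^2$. If we fix all momenta outside the selected blocks, one member of each selected block is therefore confined to a given disc. By \eqref{eq-diffuse}, $|\la\Xi,\Xi_{\pi'}\ra|\leq\beta_N^{l/10}$. There are at most $(6M)^{4l}$ such $\pi'$, so the sum is at most $2$ for large $N$.
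\end{proof}

On the Fock space over $\fh_1\oplus\fh_2$, with annihilation operators $\widetilde a_x$ and $B_{xx'}$, consider the quadratic Hamiltonian
\[
\widetilde L=d\Gamma(H_0)+\tZ^\dagger\tZ,\qquad\tZ=\sqrt2B+\tD,
\]
where $\tD$ is $\Ds$ with $a$ replaced by $\widetilde a$. Let $\widetilde U(t)$ be its propagator and $\te(t)=\widetilde U(t)\Omega$. We use the subadditive weight $\varpi(p)=1+|p|/N+\omega(p)/\Lambda$, and put $W_l=d\Gamma(\varpi(P)^{2l})$.

\begin{lemma}\label{lm-pair}
For every $l\geq0$,
\begin{equation}\label{eq-pair}
\la\te,W_l\te\ra\prec1,\qquad\|\varpi(P)^l\tZ\te\|_{L^2_tV}\prec1 ,
\end{equation}
where in the second bound $P$ acts on $(x,x')$. Moreover, $B_{xx'}\te$ is a regular function of $(x,x')$, and $\|\la y\ra^{-1}B\te\|_{L^2_t}$ is small.
\end{lemma}

\begin{proof}
The function $\Theta=\sqrt2\,\widetilde U^*B\te$ vanishes at $t=0$ and solves
\begin{equation}\label{eq-Theta}
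(i\partial_t-H_0)\Theta=Q_2V_N\widetilde U^*\tZ\te=Q_2V_N\big(\Theta+\widetilde U^*\tD\te\big).
\end{equation}
So $f=\sqrt{V_N}\,\widetilde U^*\tZ\te$ satisfies $(1-\sK')f=\sqrt{V_N}\,\widetilde U^*\tD\te$, where $\sK'$ is $\sK$ with $Q_2$ inserted next to the propagator. Apart from $|\xi_\perp|\geq N^{1/4}$, the conditions defining $\fh_2$ commute with $V_N$. On the subspace that they define, $\sK'-\sK$ is small by Lemmas \ref{lm-duh} and \ref{lm-free}(a). On its complement, $\sK'=0$. Since $\sK'$ commutes with $P$, Lemma \ref{lm-two} gives
\begin{equation}\label{eq-flux}
\int_0^t\|\varpi^l\tZ\te\|_V^2\,ds\leq C\int_0^t\|\varpi^l\tD\te\|_V^2\,ds .
\end{equation}

Since $[W_l,B]=-\varpi^{2l}B$ and $\la\tZ\te,\varpi^{2l}\tZ\te\ra_V$ is real,
\[
\frac d{dt}\la W_l\ra={\rm Im}\,\big\la\tZ\te,[W_l,\tZ]\te\big\ra_V={\rm Im}\,\big\la\varpi^l\tZ\te,\ \varpi^l\tD\te+\varpi^{-l}[W_l,\tD]\te\big\ra_V .
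\]
We claim that
\[
\|\varpi^l\tD\te\|_V^2+\|\varpi^{-l}[W_l,\tD]\te\|_V^2\leq C_l\la W_l\ra+r_l,\qquad r_0\prec1,\quad r_l\prec1+\la W_0\ra .
\]
For the term $\phi(x)\widetilde a_{x'}$ this follows from $\int\varpi^l|\widehat\phi|\leq C_l$. For the other terms and $l=0$, it follows from $\|\mu\|_\op+\|\nu\|_\op\lesssim1$ and $\|\la y\ra^{-1}\nu\|_\HS\prec1$. For $l>0$, note that by regularity both variables of $\mu\Pi$ and $\nu\Pi$ have $\varpi\prec1$, up to negligible parts. Now \eqref{eq-flux} and Gronwall's inequality give \eqref{eq-pair}, first for $l=0$ and then for all $l$.

By \eqref{eq-pair}, $V_N\tD\te$ is regular. Solving \eqref{eq-Theta} with the group of $H_0+Q_2V_NQ_2$ shows that $\Theta$ is regular, since the powers of $1+H_0/N^2$ and of $1+(H_0+Q_2V_NQ_2)/N^2$ define equivalent norms. The last claim follows from \eqref{eq-Theta}, \eqref{eq-pair} and Lemmas \ref{lm-duh} and \ref{lm-free}(c), because the members of a pair are fast.
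\end{proof}

The triples all occupy one state. Let $w(t)$ be the three-particle solution of
\[
i\partial_tw=H^{(3)}w+\cA^\dagger\Df\Omega,\qquad w(0)=0 .
\]
We set $w'=Q_3w$ and $\zeta=\cA w'+\Df\Omega$. Thus $\zeta_{xx'}$ is a one-particle vector, whose variable we call $x''$.

\begin{lemma}\label{lm-triple}
The functions $w$, $w'$ and $\zeta$ are regular, and $\|w\|+\|\zeta\|_{L^2_tV}\prec1$. The quantities $\|w-w'\|$, $\|\cA(w-w')\|_{L^2_tV}$ and $\|\la y_1\ra^{-1}w'\|_{L^2_t}$ are small, and $(i\partial_t-H_0)w'-\cA^\dagger\zeta$ is a small forcing.
\end{lemma}

\begin{proof}
The source is the symmetrization of a multiple of $V_N\chi$. It is regular, and $\|v\chi\|\prec1$. Hence $w$ is regular. Lemmas \ref{lm-duh} and \ref{lm-few}, with $E=N^\epsilon$ for arbitrary $\epsilon>0$, give $\|w\|+\|v_{ij}w\|_{L^2_t}\prec1$. The smallness of $\la y_1\ra^{-1}w'$ then follows from Lemmas \ref{lm-duh} and \ref{lm-free}(c).

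The functions $V\psi_{\sigma\sigma'}$ are axially symmetric and the envelopes are Schwartz. So $\cJ^l$ applied to $m$, $q$, $\chi$ and $w$ has norm at most $C_lN^C$. Therefore the cutoffs on $\omega(P)$ and $\cJ$ in $Q_3$ have a negligible effect.

Let $\Pi_i=\1(|p_{i\perp}|<N^{1/4})$, and apply $\Pi_1$ to the equation for $w$. It annihilates the source term in which $x_1$ plays the role of $x''$. All terms containing $V_N(x_1-x_j)$ become small forcings, by Lemma \ref{lm-free}(a). Hence $(i\partial_t-H_0-V_N(x_2-x_3))\Pi_1w$ is a small forcing. By \eqref{eq-smallforcing} and Lemma \ref{lm-two}, $\sqrt{V_N}(x_2-x_3)\Pi_1w$ is small in $L^2_t$. So $(i\partial_t-H_0)\Pi_iw$ is a small forcing for each $i$, and hence so is $(i\partial_t-H_0)(w-w')$. The remaining claims follow from \eqref{eq-smallforcing}.
\end{proof}

\subsection{The approximate solution}\label{ssec-app}

Define $\vartheta(t)$ by $i\dot\vartheta=\la\Omega,(\Df)^\dagger\zeta\ra$ and $\vartheta(0)=0$. We have $\frac d{dt}\|w\|^2=2\,{\rm Im}\la w,\cA^\dagger\Df\Omega\ra$, so Lemma \ref{lm-triple} shows that $2\,{\rm Re}\,\vartheta+\|w'\|^2$ is small. Thus the coherent vector $e^\vartheta e^{w'}$ over $\fh_3$ has norm close to one. We put
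\[
\Phi'\Xi=\Phi\,\1_{\leq M}\big(\Xi\otimes e^\vartheta e^{w'}\big),\qquad\eta_*=\Phi'\te ,
\]
where $\1_{\leq M}$ restricts the number of clusters. By Lemma \ref{lm-Phi}, $\|\Phi'\|\leq M^C$.

The state $\te$ is pure and quasi-free, and $e^{w'}$ is coherent. Their expected numbers of clusters are $\prec1$. Such states have exponential number tails on the scale of one plus the expected number. So the sectors with more than $M/2$ clusters are negligible, and we omit the truncation errors in the identities below.

We call a vector with $O(M)$ particles {\em energy localized} if $\|(1+\cK/(N^2M^4))^l\Xi\|\leq C_lN^C$ for all $l$, with $C$ independent of $l$. Since $V$ is smooth, $\cK$ may be replaced by $\bH$ in this definition. Hence $e^{-it\cK}$ and $e^{-it\bH}$ preserve the property. So do $L$, $\cA^\dagger Z$ and $\cA^\dagger D$, because all their kernels are smooth on the scale $1/N$.

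\begin{proposition}\label{prop-app}
We have $\eta_*(0)=\Omega$, and $(i\partial_t-L)\eta_*$ is an energy localized small forcing with $O(M)$ particles.
\end{proposition}

\begin{proof}
By Lemmas \ref{lm-pair} and \ref{lm-triple}, $\eta_*$ and $\partial_t\eta_*$ are energy localized. By the definition of $\te$ and Lemma \ref{lm-triple},
\begin{equation}\label{eq-left}
(i\partial_t-\cK)\eta_*=\Phi'\tZ^\dagger\tZ\te+(\cA^\dagger\zeta+i\dot\vartheta)\cdot\eta_*+\mbox{small forcing}.
\end{equation}
We show in three steps that $Z^\dagger Z\eta_*$ has the same form. Throughout, creating or selecting a bounded number of particles or clusters costs a factor $M^C$.

{\em Step 1.} We claim that
\begin{equation}\label{eq-step1}
Z\eta_*=\Phi'\tZ\te+\zeta\cdot\eta_*+F,\qquad\|F\|_{L^2_tV}\ \mbox{small}.
\end{equation}
Annihilation operators act on products by the Leibniz rule. If $\cA_{xx'}$ removes both members of one pair, we obtain $\Phi'\sqrt2B\te$. If it removes two members of one triple, we obtain $(\cA w')\cdot\eta_*$. Otherwise $x$ and $x'$ belong to different clusters, and \eqref{eq-bern} bounds the result by $M^CN^{-1/2}\Lambda^4$.

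The operator $\Ds$ gives $\Phi'\tD\te$, except when $\phi(x)a_{x'}$ or $\phi(x')a_x$ removes a member of a pair or a triple; the terms containing $\Pi$ do not act on fast particles. These exceptional terms are bounded by $M^C(\|\la y\ra^{-1}B\te\|+\|\la y_1\ra^{-1}w'\|)$, which is small in $L^2_t$. Finally, $\Df\eta_*=(\Df\Omega)\cdot\eta_*$, and $\De\eta_*$ is small by \eqref{eq-D}. This proves \eqref{eq-step1}.

Now $\cA^\dagger F$ is a small forcing by Lemma \ref{lm-free}(a), and $D^\dagger F$ is small in $L^1_t$ by \eqref{eq-D}. Likewise, $(\De)^\dagger$ applied to the two main terms of \eqref{eq-step1} is small in $L^1_t$. It remains to apply $\cA^\dagger$, $(\Ds)^\dagger$ and $(\Df)^\dagger$ to these two terms.

{\em Step 2: the term $\Phi'\tZ\te$.} We have
\[
\cA^\dagger\Phi'\tZ\te-\Phi'(\sqrt2B)^\dagger\tZ\te=\frac12\int a_x^*a_{x'}^*\,\Phi'\big((1-Q_2)V_N\tZ\te\big)_{xx'}\,dxdx' .
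\]
The part with $\omega(P)>\Lambda^2$ is negligible by \eqref{eq-pair}. The part which is not invariant under rotations of $r_\perp$ comes from $\tD\te$ only. Such a rotation moves $y$ and $y'$ by $O(1/N)$, while transverse derivatives of $\tD\te$ cost at most $\Lambda^2$. So this part is small in $L^2_tV$. The part with $|\xi_\perp|<N^{1/4}$ is a small forcing by Lemma \ref{lm-free}(a) and \eqref{eq-pair}.

Next, $(\Ds)^\dagger\Phi'\tZ\te=\Phi'\tD^\dagger\tZ\te$ up to a negligible error. Indeed, $(\Ds)^\dagger$ annihilates only particles in the range of $\Pi$, and by \eqref{eq-pair} the particle it creates lies in $\fh_1$ up to a negligible part.

Finally, $(\Df)^\dagger\Phi'\tZ\te$ is negligible. This is because $\chi$ is regular and $x''$ is fast, so the pair $(x,x')$ has $|P_\perp|\geq N^{1/4}/2$ in $\chi$, whereas it has $|P_\perp|\prec\Lambda$ in $\tZ\te$.

{\em Step 3: the term $\zeta\cdot\eta_*$.} Clearly $\cA^\dagger(\zeta\cdot\eta_*)=(\cA^\dagger\zeta)\cdot\eta_*$. By the commutation relations,
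\[
(\Df)^\dagger(\zeta\cdot\eta_*)=i\dot\vartheta\,\eta_*+d\Gamma(S)\eta_*,\qquad\|S\|_\op\lesssim\|\zeta\|_V\|q\Pf\|_\op .
\]
The last term is small in $L^1_t$ by Lemma \ref{lm-q}(b).

In $\zeta$, as in $\chi$, the pair $(x,x')$ has $|P_\perp|\geq N^{1/4}/2$ up to a negligible part. So the terms of $(\Ds)^\dagger$ containing $\mu\Pi$ or $\nu\Pi$ are negligible. The remaining term multiplies $\eta_*$ by a two-particle vector with kernel proportional to
\[
\sqrt N\int V_N(x-x')\overline{\phi(x)}\,\zeta(x,x',x'')\,dx .
\]
After multiplication by $\la y'\ra$, this kernel still has norm $O(\|\zeta\|_V)$. Its variable $x'$ has $|p'_\perp|\geq N^{1/4}/4$ up to a negligible part. By Lemma \ref{lm-free}(c), the product is a small forcing.

Adding the three steps and comparing with \eqref{eq-left} proves the proposition.
\end{proof}

\subsection{Stability}\label{ssec-stab}

A small forcing may be large in $L^1_t$, so unitarity cannot be applied to $\eta_*$ directly. We first correct it.

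\begin{proposition}\label{prop-stab}
There is $\eta(t)$ with $O(M)$ particles and $\eta(0)=\Omega$, such that $(i\partial_t-L)\eta$ has $O(M)$ particles and is small in $L^1_t$.
\end{proposition}

\begin{proof}
Let $\eta_0$ solve $(i\partial_t-\cK)\eta_0=-(i\partial_t-L)\eta_*$ with zero data, and put $F_1=-Z\eta_0$. By Proposition \ref{prop-app}, \eqref{eq-smallforcing} and \eqref{eq-D}, $F_1$ is small in $L^2_tV$. We have
\[
(i\partial_t-L)(\eta_*+\eta_0)=\cA^\dagger F_1+D^\dagger F_1,
\]
and the last term is small in $L^1_t$. Choose $c>0$ with $\|F_1\|_{L^2_tV}+\|d\|_{L^2_t}\lesssim N^{-c}$, and let $\lambda=N^c$. For $j\geq1$, define recursively
\[
(i\partial_t-\bH+i\lambda)\eta_j=-\cA^\dagger F_j,\qquad\eta_j(0)=0,\qquad F_{j+1}=-D\eta_j .
\]
Since $L=\bH+\cA^\dagger D+D^\dagger Z$,
\begin{equation}\label{eq-iter}
\cA^\dagger F_j+(i\partial_t-L)\eta_j=\cA^\dagger F_{j+1}-i\lambda\eta_j-D^\dagger Z\eta_j .
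\end{equation}

Let $\epsilon_j=\|F_j\|_{L^2_tV}$. By induction, $\cA^\dagger F_j$ is energy localized. Up to negligible errors, we may thus restrict to $\bH\leq N^2M^5$ and apply Lemmas \ref{lm-duh} and \ref{lm-few}. The damping does no harm, as $e^{-\lambda|t-s|}$ is an average of the functions $e^{i\tau(t-s)}$. We obtain $\|\cA\eta_j\|_{L^2_tV}\leq M^C\epsilon_j$. Pairing the equation with $\eta_j$ gives
\[
\|\eta_j\|^2_{L^\infty_t}+\lambda\|\eta_j\|_{L^2_t}^2\lesssim\epsilon_j\|\cA\eta_j\|_{L^2_tV}\leq M^C\epsilon_j^2 .
\]
By \eqref{eq-D},
\[
\epsilon_{j+1}\leq M^C\big(\lambda^{-1/2}+\|d\|_{L^2_t}\big)\epsilon_j\leq N^{-c/4}\epsilon_j ,
\]
again up to a negligible error. The last two terms of \eqref{eq-iter} are $O(M^C\lambda^{1/2}\epsilon_j)=O(N^{-c/4})$ in $L^1_t$.

After a bounded number of steps, $\epsilon_{j+1}\leq N^{-2}$. Then $\|\cA^\dagger F_{j+1}\|_{L^1_t}\leq NM^C\epsilon_{j+1}$ is small, and we take $\eta=\eta_*+\eta_0+\dots+\eta_j$.
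\end{proof}

\subsection{Return to the $N$-particle system}\label{ssec-N}

Let $P_N$ be the projection onto the $N$-particle sector. As in \cite{RS}, we use that $\Psi_N(0)=c_NP_NG(0)\Omega$ with $c_N\lesssim N^{1/4}$. This factor is compensated by the bound
\begin{equation}\label{eq-local}
\|P_NG(t)\Xi\|\lesssim(M/N)^{1/4}\|\Xi\|\qquad\mbox{for $\Xi$ with $O(M)$ particles}.
\end{equation}
To prove it, let $\|\Xi\|=1$, $\Psi=G\Xi$ and $\alpha=\la\phi,\sqrt N\phi+h\ra$. The mass decays at most exponentially by \eqref{eq-eff}, so $|\alpha|\gtrsim\sqrt N$. By \eqref{eq-G} and Lemma \ref{lm-G}, the operator $(a(\phi)-\alpha)^j$ and its adjoint map $\Psi$ to vectors of norm $O(M^{j/2})$. The operator $(a(\phi)-\alpha e^{i\theta})^j$ does the same to $e^{i\theta\cN}\Psi$. Expanding
\[
\alpha^2(e^{i\theta}-1)^2=\big((a(\phi)-\alpha)-(a(\phi)-\alpha e^{i\theta})\big)^2
\]
between these two vectors gives $|\la\Psi,e^{i\theta\cN}\Psi\ra|\lesssim\min(1,M/(N\theta^2))$ for $|\theta|\leq\pi$. Integration over $\theta$ proves \eqref{eq-local}.

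By \eqref{eq-L}, Proposition \ref{prop-stab} and Duhamel's formula, $\|\eta\|\leq2$. Applying \eqref{eq-local} to the vector $(i\partial_t-L)\eta$, we also get that
\begin{equation}\label{eq-norm}
\|\Psi_N(t)-c_NP_NG(t)\eta(t)\|\quad\mbox{is small}.
\end{equation}

Let $F\in L^2(\X^k)$ be symmetric and normalized, and let $a(F)=\int\overline F\,a_{x_1}\cdots a_{x_k}$. Insert \eqref{eq-G} into $N^{-k/2}G^*a(F)G$, and normal order the result. Each contraction has a kernel of Hilbert-Schmidt norm $O(\sqrt N)$. So a term with $j$ fields in place of $\sqrt N\phi+h$ has norm $O((M^{1/2}N^{-1/4})^j)$ on vectors with $O(M)$ particles. Hence
\[
N^{-k}G^*a(F)^*a(F)G\,\eta-|\la F,\phi^{\otimes k}\ra|^2\eta
\]
is a small vector with $O(M)$ particles, uniformly in $F$. The operator $N^{-k}a(F)^*a(F)$ commutes with $P_N$ and is bounded by one on its range. By \eqref{eq-local} and \eqref{eq-norm}, $\la F,\gamma_N^{(k)}F\ra-|\la F,\phi^{\otimes k}\ra|^2$ is small, uniformly in $F$. Thus $\gamma_N^{(k)}-(|\phi\ra\la\phi|)^{\otimes k}$ is small in operator norm. Since its trace norm is bounded, it is also small in Hilbert-Schmidt norm.

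This concludes the proof of Theorem \ref{thm-1}, up to Lemma \ref{lm-few}. \qed

\section{Proof of Theorem \ref{thm-2}}

\subsection{The condensate fraction}

The statements on eigenvalues follow from Theorem \ref{thm-1} and \eqref{eq-mass}. If $\kappa=0$, the limiting mass is one, so the other eigenvalues of $\gamma_N^{(k)}$ sum to $o(1)$. This gives convergence in trace norm. If $\kappa>0$, then $\int|\ff|^2>0$, and the overlap assumption gives $\cI(t)>0$ for every $t>0$.

\subsection{The halo}

Let $S$ be a one-particle operator with $\|S\|\leq1$. By \eqref{eq-G},
\[
G^*d\Gamma(S)G\,\eta=\big(\la\sqrt N\phi+h,S(\sqrt N\phi+h)\ra+\tr(S\nu\nu^*)\big)\eta+O(\sqrt NM).
\]
Arguing as in Section \ref{ssec-N} and using $\|\nu-q\|_\HS\prec1$, we find that
\begin{equation}\label{eq-trace}
\tr\,\big|\gamma_N^{(1)}-|\phi\ra\la\phi|-N^{-1}qq^*\big|\to0 .
\end{equation}
The term $|\phi\ra\la\phi|$ gives the first sum in \eqref{eq-halo}. By \eqref{eq-mass} and \eqref{eq-trace}, $N^{-1}\|q\|_\HS^2$ converges to the total mass of the claimed halo. This settles the case $\kappa=0$. For $\kappa>0$, it remains to prove the lower bound for $N^{-1}\tr(F(p/N)qq^*)$ with $F\geq0$.

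The parts of $q$ with $P_z$ near $0$, $2K$ and $-2K$ are orthogonal up to negligible errors. We keep only the first, and restrict it to $|j|\leq(1-\epsilon)K$ and $|\lambda|\leq N^{3/2}$, where now $\lambda=2\xi^2-2K^2$. In this region,
\[
|\widehat q(t,P,\xi)|=\big(8\pi|\ff(\xi/|\xi|)|+o(1)\big)\Big|\int_0^te^{is(\lambda+2K^2+P^2/2)}\,\widehat{\phi_+\phi_-}(s,P)\,ds\Big| ,
\]
and $F(p/N)$ may be replaced by $F(\kappa\xi/|\xi|)$.

The measure $d\xi_\perp$ is $\frac14d\lambda$ times the azimuthal measure. The function $e^{2iK^2s}\phi_+\phi_-$ has time frequencies of order $K$. So Plancherel's theorem in $\lambda$ and $P$ turns the square of the last factor into
\[
2\pi\int_0^t\|\phi_+\phi_-\|^2ds+o(1)=2\pi\,\cI(t)+o(1).
\]
The sum $N^{-1}\sum_j$, together with the azimuthal integral, converges to $\kappa\int d{\bf n}$ over the band $|{\bf n}\cdot e|\leq1-\epsilon$. Including the factor $(2\pi)^{-3}$ from Plancherel's theorem in $\xi$, the constant is $(2\pi)^{-3}\cdot\frac14\cdot2\pi\cdot\kappa\cdot(8\pi)^2=4\kappa$. Letting $\epsilon\to0$ completes the proof of Theorem \ref{thm-2}. \qed

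\section{Proof of Lemma \ref{lm-few}}\label{sec-few}

Finally, we prove the few-body smoothing estimate. We use the convexity argument of Lavine \cite{La}, which also underlies the interaction Morawetz estimates in \cite{CKSTT,GM,CPT}. On $\X$ a convex weight can depend only on the two free directions, and its bi-Laplacian then has no sign. We remove the resulting error with a second multiplier, supported at low frequencies.

Let $\ell=n\log N$ and $\theta=\ell^{-25}$. We may assume $\theta\geq1/N$, since otherwise $\|v\|_\infty=N$ already gives the claim. Let $\psi(t)$ be a normalized solution with $H^{(n)}\leq EN^2$. Write $V_{ij}=V_N(x_i-x_j)$, $y_{ij}=y_i-y_j$, and
\[
\mathcal X=\sum_{i<j}\int_0^T\la\psi,V_{ij}\psi\ra\,dt .
\]
Regarding $\sum V_{ij}\psi$ as a source for the free evolution, Lemmas \ref{lm-duh} and \ref{lm-free}(a) give
\begin{equation}\label{eq-source}
\|S\psi\|_{L^2_t}\lesssim\ell\,(1+\sqrt{\mathcal X})\qquad\mbox{if }\kn S\lesssim1,\ \|S\|\leq N^2 .
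\end{equation}
Here and below, $\kn\cdot$ refers to the free evolution. So it suffices to bound $\mathcal X$.

{\em Step 1.} Let $R=1/(\theta N)$, $b(y)=(R^2+|y|^2)^{1/2}$, $\mathcal B=\sum_{i<j}b(y_{ij})$ and $\varrho(y)=\la y/R\ra^{-3}$. Then $\nabla^2b\geq\varrho/R$ and $|\Delta^2b|\lesssim\varrho/R^3$. We use the identity
\[
\frac d{dt}\la i[H_0,\mathcal B]\ra=4\la\nabla\psi,\nabla^2\mathcal B\,\nabla\psi\ra-\la\Delta^2\mathcal B\ra-2\sum_{i<j}\la\nabla\mathcal B\cdot\nabla V_{ij}\ra ,
\]
in which $|\la i[H_0,\mathcal B]\ra|\lesssim n^2N\sqrt E$. The vector $\nabla_{y_i}V_{ij}$ is a nonpositive multiple of $y_{ij}$. By convexity, $y_{ij}\cdot(\nabla b(y_{il})-\nabla b(y_{jl}))\geq0$ for every third particle $l$. Hence
\[
-\nabla\mathcal B\cdot\nabla V_{ij}\geq R^{-1}V'_{ij},\qquad V'_{ij}:=-y_{ij}\cdot\nabla_{y_i}V_{ij}\geq0 .
\]
Let $\nabla_{ij}$ be the derivative in $y_{ij}$ at fixed $y_i+y_j$, and let $\varrho_{ij}=\varrho(y_{ij})$. Integrating in time and multiplying by $R$, we get
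\begin{equation}\label{eq-mor}
\sum_{i<j}\int_0^T\Big(\|\varrho_{ij}^{1/2}\nabla_{ij}\psi\|^2+\la V'_{ij}\ra\Big)dt\lesssim\frac{n^2\sqrt E}\theta+R^{-2}\sum_{i<j}\|\varrho_{ij}^{1/2}\psi\|^2_{L^2_t}.
\end{equation}
The left side controls $\mathcal X$. Indeed, integration by parts gives
\[
2\la V_{ij}\ra=\la V'_{ij}\ra-2\,{\rm Re}\la\psi,V_{ij}\,y_{ij}\cdot\nabla_{ij}\psi\ra\leq\la V'_{ij}\ra+\la V_{ij}\ra+C\|\varrho_{ij}^{1/2}\nabla_{ij}\psi\|^2,
\]
because $|y_{ij}|^2V_{ij}\lesssim\varrho_{ij}$.

Let $I_{ij}$ be convolution in $y_{ij}$ with a Schwartz function of integral one and compactly supported Fourier transform, scaled to width $\epsilon R$. Since $\varrho$ varies on the scale $R$,
\[
\|\varrho_{ij}^{1/2}(1-I_{ij})\psi\|\lesssim\epsilon R\,\|\varrho_{ij}^{1/2}\nabla_{ij}\psi\| .
\]
For a fixed small $\epsilon$, this part is absorbed by the left side of \eqref{eq-mor}. With $S_{ij}=R^{-1}\varrho_{ij}^{1/2}I_{ij}$, we obtain
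\begin{equation}\label{eq-X}
\mathcal X\lesssim n^2\theta^{-1}\sqrt E+\sum_{i<j}\|S_{ij}\psi\|_{L^2_t}^2 .
\end{equation}

{\em Step 2.} Fix $S=S_{ij}$. By Lemma \ref{lm-free}(b), $\kn S\lesssim1$. Hence
\[
O(t)=\int_t^Te^{i(s-t)H_0}S^*S\,e^{-i(s-t)H_0}ds
\]
is uniformly bounded. It acts only on $y_{ij}$, and on its range $|p_{i\perp}-p_{j\perp}|\lesssim\theta N$. Differentiating $\la\psi,O\psi\ra$ gives
\[
\|S\psi\|^2_{L^2_t}\lesssim1+{\sum_{k<l}}'\ \|\sqrt{V_{kl}}\,\psi\|_{L^2_t}\,\|v_{kl}O\psi\|_{L^2_t},
\]
where the sum runs only over the pairs which meet $\{i,j\}$. For each of them, the range of $O$ confines one transverse momentum to a disc as in Lemma \ref{lm-free}(a). Moreover,
\[
(i\partial_t-H_0)O\psi=-iS^*S\psi+\sum_{k'<l'}OV_{k'l'}\psi ,
\]
and $\kn{v_{k'l'}O}\lesssim\log N$ by Lemma \ref{lm-duh}. Lemmas \ref{lm-duh} and \ref{lm-free}(a), together with \eqref{eq-source}, now give
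\[
\|v_{kl}O\psi\|_{L^2_t}\lesssim\theta^{1/4}\ell^3(1+\sqrt{\mathcal X}).
\]
Inserting this in \eqref{eq-X}, we find
\[
\mathcal X\lesssim n^2\theta^{-1}\sqrt E+\theta^{1/4}\ell^6(1+\mathcal X).
\]
Since $\theta^{1/4}\ell^6=\ell^{-1/4}\to0$, we conclude that $\mathcal X\lesssim\ell^{27}\sqrt E$ for large $N$. By \eqref{eq-source} with $S=v_{ij}$, this proves Lemma \ref{lm-few}. \qed

\end{document}
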